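\documentclass{article}

\usepackage{enumerate}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Amenability is equivalent to $CD(0,\infty)$ on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a countable group carries a symmetric random walk satisfying the Bakry-\'Emery condition $CD(0,\infty)$ if and only if it is amenable. It carries one satisfying $CD(0,n)$ with finite $n$ if and only if it is finitely generated and virtually abelian. Neither result assumes bounded degree, a lower bound on the jump rates, or a moment condition. We also determine the groups for which the walk can be chosen finitely supported. As an application, amenability is the only obstruction to making all finite quotients of a residually finite group non-negatively curved with one set of weights.
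\end{abstract}

\tableofcontents

\section{Introduction}

On a closed $n$-dimensional Riemannian manifold, non-negative Ricci curvature is equivalent to the Bochner inequality
\[
\frac12\Delta|\nabla f|^2-\langle\nabla f,\nabla\Delta f\rangle\geq\frac1n(\Delta f)^2,
\]
and it forces the fundamental group to be virtually abelian \cite{CG}. Under the name $CD(0,n)$, this inequality makes sense for general Markov generators \cite{BE}, and in particular for weighted graphs \cite{Sch,LY}.

Its effect on the growth of graphs with bounded geometry is by now well understood. M\"unch \cite{Mu} used a modified heat equation to prove volume doubling and to exclude expanders under $CD(0,n)$. Russ and Pajot \cite{RP} extended his method to infinite graphs. Under the weaker condition $CD(0,\infty)$, expanders were excluded by Salez \cite{Sa}. Volume doubling under $CD(0,\infty)$ was proven by Blachar, Pajot and Salez \cite{BPS} for edge-regular graphs, by Guo, Huang and Huang \cite{GHH} for unweighted graphs, and by Ding, Liu and Zhou \cite{DLZ} for weighted graphs. In particular, a group with a finitely supported symmetric walk satisfying $CD(0,\infty)$ has polynomial growth. For Ollivier curvature, polynomial growth of Cayley graphs is due to Brena, Hutchcroft and M\"unch \cite{BHM}, and Brena and Bru\`e \cite{BB} showed that the group is then virtually abelian.

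All these doubling theorems need a positive lower bound on the jump rates, and with such a bound the dimension turns out to be dispensable. This leaves open what non-negative curvature means by itself, and what the dimension adds to it. For groups, it is known that all symmetric walks on abelian groups satisfy $CD(0,\infty)$, see \cite{CY,KKRT}. In the other direction, $CD(0,\infty)$ gives the Liouville property \cite{Hua} and hence amenability. On $\Z$, Spener, Weber and Zacher \cite{SWZ} proved that non-increasing kernels with finite second moment have finite dimension, while kernels of fractional type do not.

In this paper, we answer both questions for all countable groups $G$. All random walks are symmetric and generate $G$.
\begin{enumerate}[(i)]
\item $G$ carries a walk satisfying $CD(0,\infty)$ if and only if $G$ is amenable (Theorem~\ref{thm:amenable}).
\item $G$ carries a walk satisfying $CD(0,n)$ for some $n<\infty$ if and only if $G$ is finitely generated and virtually abelian (Theorem~\ref{thm:dimension}).
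\item $G$ carries a finitely supported walk satisfying $CD(0,\infty)$ if and only if it acts isometrically on a Euclidean space such that the stabilizer of the origin is finite and the orbit of the origin is a lattice (Theorem~\ref{thm:finite}).
\end{enumerate}
Thus, curvature alone allows exponential growth, as for the lamplighter group $(\Z/2\Z)\wr\Z$. Finite dimension alone restores the conclusion of the Riemannian theory. The class in (iii) is strictly smaller than the class in (ii), see Corollary~\ref{cor:flat}.

Statement (i) strengthens the theorem of Kaimanovich, Vershik \cite{KV} and Rosenblatt \cite{Ro} that every amenable group carries a Liouville walk. We borrow their idea of mixing almost invariant measures of infinitely many scales. The Liouville property only requires $\ell_1$ estimates. Curvature, however, can be tested with functions living on the boundary of a F{\o}lner set, where such estimates say nothing. We therefore construct almost invariant measures which satisfy a pointwise commutation inequality with a given measure (Lemma~\ref{lem:absorb}). The negative curvature created at one scale is then paid for by the larger scales (Lemma~\ref{lem:criterion}).

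For (ii), we first show that finite dimension forces a finite second moment (Theorem~\ref{thm:moment}). This is enough to replace the chain rule at large scales and gives volume doubling (Theorem~\ref{thm:doubling}). We then exclude non-abelian nilpotent groups by computing the L\'evy area of two steps (Theorem~\ref{thm:abelian}). The converse uses a walk with band-limited kernel.

\subsection{Setup and Notation}

Let $G$ be a countable group with neutral element $e$. A \emph{random walk} on $G$ is a probability measure $\mu$ with $\mu(s)=\mu(s^{-1})$ whose support generates $G$. It defines the weighted Cayley graph with jump rates $q(x,y)=\mu(x^{-1}y)$, which need not be locally finite. Its Laplacian
\[
\Delta f(x):=\sum_s\mu(s)\big(f(xs)-f(x)\big)
\]
is bounded on $\ell_\infty(G)$ and generates the heat semigroup $P_t=e^{t\Delta}$. We set
\[
2\Gamma(f,g):=\Delta(fg)-f\Delta g-g\Delta f,\qquad
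2\Gamma_2(f,g):=\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(\Delta f,g),
\]
and abbreviate $\Gamma f:=\Gamma(f,f)$ and $\Gamma_2f:=\Gamma_2(f,f)$. The walk satisfies $CD(0,n)$, where $n\in(0,\infty]$, if
\[
\Gamma_2f\geq\frac1n(\Delta f)^2
\]
for all bounded $f$. It suffices to check this at $e$ for functions with $f(e)=0$. The condition does not change if $\Delta$ is multiplied by a positive constant.

We write $1_x$ for the point mass at $x$. For measures $\nu,\phi$ on $G$, we set $(s\phi)(z):=\phi(s^{-1}z)$ and $\nu*\phi:=\sum_s\nu(s)\,s\phi$, and $\nu^j$ is the $j$-th convolution power. The heat kernel is $p_t:=P_t1_e$, so that $P_tf(x)=\sum_z(xp_t)(z)f(z)$ and $p_t(z)=p_t(z^{-1})$.

If $G$ is finitely generated, then $|x|$ is the word length with respect to a finite symmetric generating set $S\subset\supp\mu$, and $B_r:=\{x:|x|\leq r\}$. The walk has \emph{finite second moment} if $\sum_s\mu(s)|s|^2<\infty$. A lattice in $\R^k$ is a discrete subgroup of rank $k$.

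\subsection{Basics on the $\Gamma$-calculus and amenability}

Let $a,b$ be independent with law $\mu$. Expanding the definition gives the well known formula
\begin{equation}\label{eq:G2}
4\Gamma_2f(x)=\E\big(f(xab)-2f(xa)+f(x)\big)^2-2\Var f(xa).
\end{equation}
By truncation, $CD(0,n)$ at $x$ extends to all $f$ for which $f(xa)$ and $f(xab)$ are square integrable. If $\ell$ and $f$ are two such functions and $\Delta\ell=0$, then polarizing \eqref{eq:G2} gives
\begin{equation}\label{eq:harm}
4\Gamma_2(\ell,f)(x)=\E\Big[\big(\ell(xab)-2\ell(xa)+\ell(x)\big)f(xab)\Big].
\end{equation}
If the elements of $\supp\mu$ commute, or if $f(x)=f(x^{-1})$ for all $x$, then
\begin{equation}\label{eq:swap}
\E\big(f(ab)-2f(a)\big)^2-2\Var f(a)=\E\big(f(ab)-f(a)-f(b)\big)^2.
\end{equation}
Indeed, the two sides differ by twice the expectation of $(f(ab)-f(a)-f(b))(f(b)-f(a))$. This expression changes sign when $(a,b)$ is replaced by $(b,a)$ in the first case, and by $(b^{-1},a^{-1})$ in the second.

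Under $CD(0,\infty)$, differentiating $P_\tau\Gamma P_{t-\tau}f$ and $P_\tau(P_{t-\tau}f)^2$ in $\tau$ yields the standard estimates
\begin{equation}\label{eq:grad}
\Gamma P_tf\leq P_t\Gamma f\qquad\text{and}\qquad 2t\,\Gamma P_tf\leq P_tf^2-(P_tf)^2,
\end{equation}
see e.g.\ \cite{KKRT,LL}. For $s\in\supp\mu$, the second one implies
\begin{equation}\label{eq:TV}
\|sp_t-p_t\|_1=\sup_{|f|\leq1}|P_tf(s)-P_tf(e)|\leq\frac1{\sqrt{t\mu(s)}}.
\end{equation}

By Reiter's criterion, $G$ is amenable if and only if there are probability measures $\phi_i$ with $\|s\phi_i-\phi_i\|_1\to0$ for all $s$ in a generating set. By F{\o}lner's criterion, the $\phi_i$ can then be chosen uniform on finite sets.

\section{Amenability}

This section is devoted to the following characterization.

\begin{theorem}[Amenability]\label{thm:amenable}
A countable group carries a random walk satisfying $CD(0,\infty)$ if and only if it is amenable.
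\end{theorem}

The walk will be a mixture of measures, each of which absorbs the previous ones in the following sense. Let $\nu$ and $\phi$ be finitely supported symmetric probability measures and let $\eps\in(0,1/2)$. We say that $\phi$ \emph{$\eps$-absorbs} $\nu$ if
\begin{equation}\label{eq:A1}
\sum_{s\in\supp\nu}\|s\phi-\nu*\phi\|_1\leq\eps^2
\end{equation}
and if, at every point of $G$,
\begin{equation}\label{eq:A2}
\phi*\nu\leq(1+\eps)\,\nu*\phi+\eps\,\phi*\phi.
\end{equation}

\subsection{Absorbing measures}

Condition \eqref{eq:A1} is Reiter's condition. To obtain \eqref{eq:A2} as well, we start from a Dirichlet eigenfunction and smooth it on both sides.

\begin{lemma}[Existence of absorbing measures]\label{lem:absorb}
Let $G$ be amenable, let $\nu$ be a finitely supported symmetric probability measure, let $\eps\in(0,1/2)$ and $z\in G$. Then some $\phi$ with $\phi(z)>0$ $\eps$-absorbs $\nu$.
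\end{lemma}

\begin{proof}
Fix $\theta\in(0,1)$ with $\theta^{-2}\leq1+\eps$. Let $0<\delta<(1-\theta)/2$ and $M\geq2$ be chosen later, in this order.

By F{\o}lner's criterion, there is a finite non-empty set $F$ with $\langle\nu*1_F,1_F\rangle\geq(1-\delta)|F|$. The operator $u\mapsto1_F\cdot(\nu*u)$ on $\ell_2(F)$ is a symmetric matrix with non-negative entries. Its Perron eigenvector gives a finitely supported $u\geq0$ with
\[
\|u\|_2=1\qquad\text{and}\qquad\nu*u\geq(1-\delta)u\quad\text{on }G.
\]
After a right translation, we can assume $u(e)>0$. Jensen's inequality gives $\nu*u^2\geq(1-2\delta)u^2$. Moreover, $\sum_s\nu(s)\|su-u\|_2^2\leq2\delta$ and $\|su^2-u^2\|_1\leq2\|su-u\|_2$. We put
\[
\psi_0:=\tfrac12\big(u^2+u^2*1_z\big),\qquad\check\psi_0(x):=\psi_0(x^{-1}),\qquad\psi:=\psi_0*\check\psi_0.
\]
Then $\psi$ is a finitely supported symmetric probability measure with $\psi(e),\psi(z)>0$. It arises from $u^2$ by convolution on the right, so
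\begin{equation}\label{eq:psi}
\nu*\psi\geq(1-2\delta)\psi\qquad\text{and}\qquad\|s\psi-\psi\|_1\leq2\sqrt{2\delta/\nu(s)}\quad\text{for }s\in\supp\nu.
\end{equation}
We define
\[
R:=c\sum_{j=0}^{M-1}\theta^j\nu^j\qquad\text{and}\qquad\phi:=R*\psi*R,
\]
where $c\in[1-\theta,1]$ makes $R$ a probability measure. Then $\phi$ is finitely supported and symmetric, and $\phi(z)>0$.

We verify \eqref{eq:A1}. As $\nu*\psi$ and $\psi$ have the same mass, \eqref{eq:psi} gives $\|\nu*\psi-\psi\|_1\leq4\delta$. Hence $\|\nu^j*\psi-\psi\|_1\leq4\delta j$ and $\|R*\psi-\psi\|_1\leq4\delta(1-\theta)^{-2}$. For $s\in\supp\nu$, we obtain
\[
\|s\phi-\phi\|_1\leq8\delta(1-\theta)^{-2}+2\sqrt{2\delta/\nu(s)}.
\]
The measure $\nu*\phi$ is an average of the $s\phi$, so \eqref{eq:A1} holds for all $M$ once $\delta$ is small enough. We fix such a $\delta$, and thereby $\psi$.

We verify \eqref{eq:A2}. Since $\nu$ commutes with $R$, we have $\nu*\phi\geq(1-2\delta)\phi\geq\theta\phi$. Together with $R*\nu\leq\theta^{-1}R+c\,\theta^{M-1}\nu^M$, this gives
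\[
\phi*\nu\leq\theta^{-2}\,\nu*\phi+c\,\theta^{M-1}R*\psi*\nu^M.
\]
On the other hand, $\psi*R\geq c\,\psi(e)1_e$, and $\nu^M$ occurs $M-1$ times in the expansion of $R*R$. Thus,
\[
\phi*\phi\geq c\,\psi(e)\,R*\psi*R*R\geq c^3\psi(e)(M-1)\,\theta^M\,R*\psi*\nu^M.
\]
So \eqref{eq:A2} holds as soon as $(1-\theta)^2\theta\,\psi(e)(M-1)\geq1/\eps$.
\end{proof}

\subsection{A curvature criterion}

We use the weights
\[
\lambda_k:=\frac14\Big(\frac34\Big)^k,\qquad\Lambda_k:=\lambda_0+\ldots+\lambda_{k-1},\qquad\eps_k:=\frac{\lambda_k}6.
\]
They satisfy $\sum_{k\geq0}\lambda_k=1$ and $\sum_{k>j}\lambda_k=3\lambda_j$.

\begin{lemma}[Curvature of a mixture]\label{lem:criterion}
Let $\phi_0=1_e$. Suppose that for every $k\geq1$, the measure $\phi_k$ $\eps_k$-absorbs $\nu_k:=\Lambda_k^{-1}\sum_{j<k}\lambda_j\phi_j$. Let $a,b$ be independent with law $\mu:=\sum_k\lambda_k\phi_k$. Then for all bounded $f$ and $g$,
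\begin{equation}\label{eq:corr}
\E\big(g(ab)-f(a)\big)^2\geq\frac12\Var f(a).
\end{equation}
\end{lemma}

\begin{proof}
For $k\geq1$, let $s,y,y'$ be independent, where $s$ has law $\nu_k$ and $y,y'$ have law $\phi_k$. We set
\[
v_k:=\Var f(s),\qquad\sigma_k:=\Var f(y),\qquad d_k:=\E\big(f(y)-\E f(s)\big)^2
\]
and
\[
A_k:=\E\big(g(ys)-f(y)\big)^2,\qquad B_k:=\E\big(g(sy)-f(s)\big)^2,\qquad T_k:=\E\big(g(yy')-f(y)\big)^2.
\]
We first claim that
\begin{equation}\label{eq:level}
A_k+B_k+2\eps_kT_k\geq\Big(\frac12-3\eps_k\Big)d_k+(1-\eps_k)v_k.
\end{equation}
We drop the index $k$. Subtracting the same constant from $f$ and $g$, we can assume $\E f(s)=0$. With $\beta:=\nu*\phi$, the Cauchy-Schwarz inequality gives
\[
\big(\E g(sy)f(s)\big)^2=\Big(\sum_{x,z}\nu(x)f(x)\big(\phi(x^{-1}z)-\beta(z)\big)g(z)\Big)^2
\leq v\,\E g(sy)^2\sum_{x,z}\nu(x)\frac{(\phi(x^{-1}z)-\beta(z))^2}{\beta(z)},
\]
where $x\in\supp\nu$ and $z\in\supp\beta$. Since $\nu(x)|\phi(x^{-1}z)-\beta(z)|\leq\beta(z)$, the last sum is at most $\eps^2$ by \eqref{eq:A1}. Therefore,
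\[
B\geq(1-\eps)\big(\E g(sy)^2+v\big).
\]
By \eqref{eq:A2} and $\E g(yy')^2\leq2(T+d)$, we have $\E g(ys)^2\leq(1+\eps)\E g(sy)^2+2\eps(T+d)$. Hence,
\[
B\geq(1-2\eps)\,\E g(ys)^2-2\eps(T+d)+(1-\eps)v.
\]
Finally, $A+\E g(ys)^2\geq\frac12\E f(y)^2=d/2$, which proves \eqref{eq:level}.

We now split the law of $(a,b)$ according to the components of the mixture from which $a$ and $b$ are drawn. As $2\eps_k\Lambda_k\leq\lambda_k$, inequality \eqref{eq:level} yields
\[
\E\big(g(ab)-f(a)\big)^2\geq\sum_{k\geq1}\Big(\lambda_k\Lambda_k(A_k+B_k)+\lambda_k^2T_k\Big)
\geq\sum_{k\geq1}\lambda_k\Lambda_k\Big(\Big(\frac12-3\eps_k\Big)d_k+(1-\eps_k)v_k\Big).
\]
The same splitting gives
\[
\Var f(a)=\frac12\E\big(f(a)-f(b)\big)^2=\sum_{k\geq1}\Big(\lambda_k\Lambda_k(d_k+v_k)+\lambda_k^2\sigma_k\Big).
\]
With $W_k:=\Lambda_kv_k$, we conclude
\begin{equation}\label{eq:balance}
\E\big(g(ab)-f(a)\big)^2-\frac12\Var f(a)\geq\sum_{k\geq1}\Big(\frac13\lambda_kW_k-\frac12\lambda_k^2\big(\Lambda_kd_k+\sigma_k\big)\Big).
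\end{equation}
The formula for the variance of a mixture of two measures reads
\[
D_k:=W_{k+1}-W_k=\lambda_k\sigma_k+\frac{\lambda_k\Lambda_k}{\Lambda_{k+1}}(d_k-\sigma_k).
\]
Since $d_k\geq\sigma_k$, both $\lambda_k\sigma_k$ and $\lambda_k\Lambda_kd_k$ are at most $D_k$. So the negative terms in \eqref{eq:balance} add up to at most $\sum_k\lambda_kD_k$ in absolute value. As $W_1=0$, the positive terms add up to
\[
\frac13\sum_{j\geq1}D_j\sum_{k>j}\lambda_k=\sum_{j\geq1}\lambda_jD_j.
\]
Thus, the right side of \eqref{eq:balance} is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
If a random walk satisfies $CD(0,\infty)$, then $G$ is amenable by \eqref{eq:TV} and Reiter's criterion. Conversely, let $G=\{z_1,z_2,\ldots\}$ be amenable. By Lemma~\ref{lem:absorb}, we can inductively choose measures $\phi_k$ as in Lemma~\ref{lem:criterion} with $\phi_k(z_k)>0$. Then $\mu$ is symmetric and has full support. Applying \eqref{eq:corr} with $(f,2f)$ in place of $(g,f)$ gives $\E(f(ab)-2f(a))^2\geq2\Var f(a)$. By \eqref{eq:G2}, this is $CD(0,\infty)$.
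\end{proof}

\begin{remark}
Inequality \eqref{eq:corr} says that the maximal correlation of $a$ and $ab$ is at most $1/\sqrt2$. For sums of independent identically distributed real random variables, this is a theorem of Dembo, Kagan and Shepp \cite{DKS}.
\end{remark}

\section{Finite dimension}

We now show that a finite dimension reduces the amenable groups to the virtually abelian ones.

\subsection{Second moments}

The dimension enters only through the following theorem.

\begin{theorem}[Second moment]\label{thm:moment}
Let $\mu$ be a random walk on a countable group $G$ satisfying $CD(0,n)$ for some $n<\infty$. Then $G$ is finitely generated and $\mu$ has finite second moment.
\end{theorem}

\begin{proof}
We write $\partial f(x,y):=f(xy)-f(x)-f(y)$. By \eqref{eq:G2} and \eqref{eq:swap}, every bounded $f$ with $f(e)=0$ and $f(x)=f(x^{-1})$ satisfies
\begin{equation}\label{eq:trace}
\big(\E f(a)\big)^2\leq\frac n4\,\E\big(\partial f(a,b)\big)^2.
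\end{equation}
Let $L:G\to[0,\infty)$ be a length function, i.e., $L(e)=0$ and $L(x)=L(x^{-1})$ and $L(xy)\leq L(x)+L(y)$. We claim $\E L(a)^2<\infty$. Suppose not. For $r\in\mathbb N$, the function $L_r:=\min(L,r)$ is again a length function. Hence $|L_r(x)-L_r(y)|\leq L_r(xy)\leq L_r(x)+L_r(y)$, which gives
\[
|\partial(L_r^2)(x,y)|\leq2L_r(x)L_r(y).
\]
We set $f_r:=L_r^2/\E L_r(a)^2$. The functions $\partial f_r$ have norm at most $2$ in $L^2(\mu\otimes\mu)$. They tend to zero pointwise since $\E L_r(a)^2\to\infty$, and so they tend to zero weakly. By Mazur's lemma, there are finite convex combinations $f$ of the $f_r$ for which $\partial f$ has arbitrarily small norm. All of them satisfy $\E f(a)=1$, contradicting \eqref{eq:trace}.

Suppose $G$ is not finitely generated. Then $G$ is the union of an increasing sequence of proper subgroups $G_0=\{e\}\subset G_1\subset\ldots$, and $\mu(G\setminus G_j)>0$ for all $j$. Choose an increasing sequence $c_j$ with $c_0=0$ and $c_j^2\mu(G\setminus G_{j-1})\geq j$. Then $L(x):=\min\{c_j:x\in G_j\}$ is a length function with $\E L(a)^2=\infty$, which is impossible. So $G$ is finitely generated, and the claim applies to the word length.
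\end{proof}

\subsection{Volume doubling}

The next proof follows the scheme of \cite[Theorem~4.1]{Mu}: the heat flow of a cutoff function stays large at the center, and a Harnack inequality spreads this bound to the double ball. Instead of the modified heat equation, we use the interpolation behind Wang's log-Harnack inequality \cite{Wa}, which was applied to graphs of bounded geometry in \cite{DLZ}. The first step is a speed estimate in the spirit of \cite{EK}.

\begin{theorem}[Volume doubling]\label{thm:doubling}
Let $G$ be finitely generated and let $\mu$ be a random walk with finite second moment satisfying $CD(0,\infty)$. Then there is $C<\infty$ such that $|B_{2r}|\leq C|B_r|$ for all $r\geq1$.
\end{theorem}

\begin{proof}
Constants $c,C$ depend only on $\mu$ and $S$. Since $S\subset\supp\mu$ is finite and the second moment is finite, the Lipschitz constant $\sup_{x,\,s\neq e}|f(xs)-f(x)|/|s|$ of a function $f$ is comparable to $\|\Gamma f\|_\infty^{1/2}$. By \eqref{eq:grad}, the semigroup increases Lipschitz constants by at most a factor $C$.

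Let $\eta(x):=(1-|x|/r)_+$. By \eqref{eq:TV}, the triangle inequality and the symmetry of $p_t$, we have $\sum_x|p_t(xs)-p_t(x)|\leq C|s|/\sqrt t$. Therefore,
\[
|\partial_tP_t\eta(e)|=\frac12\Big|\sum_{x,s}\mu(s)\big(p_t(xs)-p_t(x)\big)\big(\eta(xs)-\eta(x)\big)\Big|\leq\frac C{r\sqrt t}.
\]
So $P_T\eta(e)\geq3/4$ for $T:=cr^2$ with a suitable $c>0$.

Let $A\geq1$ be a constant to be chosen independently of $r$. For $t\in[0,T]$, we set
\[
f:=e^{A(\eta-1)},\qquad u_t:=\log P_{T-t}f,\qquad v_t:=P_tu_t.
\]
Then $u_t$ and $v_t$ take values in $[-A,0]$. The increments $\delta=u_t(xs)-u_t(x)$ satisfy $|\delta|\leq\min(A,CAe^A|s|/r)$. Using $e^\delta-1-\delta\geq\delta^2/2-|\delta|^3/6$, we get
\[
(\Delta u_t+\partial_tu_t)(x)=-\sum_s\mu(s)\big(e^\delta-1-\delta\big)\leq-\Gamma u_t(x)+E_r,
\qquad E_r:=\frac16\sum_s\mu(s)\min\Big(A,\frac{CAe^A|s|}r\Big)^3.
\]
With \eqref{eq:grad}, this gives
\[
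\partial_tv_t\leq-P_t\Gamma u_t+E_r\leq-\Gamma v_t+E_r.
\]
By dominated convergence, $r^2E_r\to0$ for fixed $A$. So for all large $r$ we have $TE_r\leq1$. Then the average $\bar v:=\frac1T\int_0^Tv_t\,dt$ satisfies
\[
v_T-1\leq\bar v\leq v_0+1\qquad\text{and}\qquad\Gamma\bar v\leq\frac1T\int_0^T\Gamma v_t\,dt\leq\frac{A+1}T.
\]
Since $v_T(e)=A(P_T\eta(e)-1)\geq-A/4$, we obtain for $x\in B_{2r}$ that
\[
\log P_Tf(x)=v_0(x)\geq\bar v(e)-1-C\sqrt{A+1}\geq-\frac A4-2-C\sqrt{A+1}.
\]
We fix $A$ such that the right side is at least $-A/2$. As $f\leq e^{-A}+\eta$ by convexity, it follows that $P_T\eta\geq e^{-A/2}-e^{-A}$ on $B_{2r}$. Hence,
\[
|B_r|\geq\sum_x\eta(x)=\sum_xP_T\eta(x)\geq\big(e^{-A/2}-e^{-A}\big)|B_{2r}|
\]
for all large $r$. The remaining radii only affect the constant.
\end{proof}

\subsection{Harmonic coordinates}

Parts (i) and (ii) of the next lemma are the harmonic realization of periodic graphs, see \cite{KS}. Part (iii) says that under non-negative curvature, the conditional mean position after one step is exactly the midpoint of the positions at times zero and two.

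\begin{lemma}[Harmonic coordinates]\label{lem:coord}
Let $G$ be finitely generated and let $\mu$ have finite second moment. Let $H$ be a normal subgroup of finite index, and let $\pi:H\to V$ be a homomorphism to a finite-dimensional real vector space.
\begin{enumerate}[(i)]
\item There is a unique $\ell:G\to V$ with $\Delta\ell=0$, $\ell(e)=0$ and $\ell(hx)=\pi(h)+\ell(x)$ for $h\in H$ and $x\in G$. It satisfies $|\ell(xs)-\ell(x)|\leq C|s|$.
\item If $H\cong\Z^k$ and $\pi$ is the inclusion into $V=H\otimes\R$, then $G$ acts isometrically on $V$, for a suitable inner product, with $x\cdot0=\ell(x)$. Every $h\in H$ acts as the translation by $\pi(h)$.
\item If $\mu$ satisfies $CD(0,\infty)$, then for all $x\in G$,
\begin{equation}\label{eq:mid}
\E\big[\ell(xab)-2\ell(xa)+\ell(x)\;\big|\;ab\big]=0.
\end{equation}
If moreover $\pi(H)$ spans $V$, then for every $x$ the vectors $\ell(xs)-\ell(x)$ with $s\in\supp\mu$ span $V$.
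\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take any $\ell_0$ with $\ell_0(hx)=\pi(h)+\ell_0(x)$. Its increments along $S$ take finitely many values, so it is Lipschitz. The function $\Delta\ell_0$ lives on the finite connected graph $G/H$, and it has mean zero because $\mu$ is symmetric. Hence $\Delta\ell_0=\Delta\chi$ for a function $\chi$ on $G/H$, unique up to a constant, and we put $\ell:=\ell_0-\chi$.

(ii) Let $A_g$ be the linear extension to $V$ of conjugation by $g$. Both $x\mapsto\ell(gx)-\ell(g)$ and $A_g\ell$ have the properties in (i) for the homomorphism $A_g\pi$, so they coincide. Thus, $g\cdot v:=A_gv+\ell(g)$ is an action. The maps $A_g$ form a finite group and therefore preserve an inner product.

(iii) Let $\xi$ be a linear form on $V$ and $f:=\xi\circ\ell$. Then $\Gamma f$ is a function on $G/H$ with $\Delta\Gamma f=2\Gamma_2f\geq0$. So $\Gamma f$ is constant and $\Gamma_2f=0$. As $\Gamma_2(\cdot,\cdot)(x)$ is positive semidefinite, we get $\Gamma_2(f,1_z)(x)=0$ for all $z$, which is \eqref{eq:mid} by \eqref{eq:harm}. If $\xi$ vanishes on the increments at one vertex, then $\Gamma f=0$ everywhere. In this case $f$ is constant and $\xi\circ\pi=0$.
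\end{proof}

\subsection{Virtually abelian groups}

We use Gromov's theorem \cite{Gr} that a finitely generated group of polynomial growth is virtually nilpotent. Such a group has a torsion-free nilpotent normal subgroup of finite index, and by Malcev's theorem this subgroup is a cocompact discrete subgroup of a simply connected nilpotent Lie group, see \cite[Chapter~II]{Ra}.

\begin{theorem}[Commutativity]\label{thm:abelian}
Let $G$ be finitely generated and let $\mu$ be a random walk with finite second moment satisfying $CD(0,\infty)$. Then $G$ is virtually abelian.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:doubling}, $G$ has polynomial growth. Let $H$ be a subgroup as above, and let $\mathfrak n$ be the corresponding Lie algebra. The natural homomorphism $\pi:H\to V:=\mathfrak n/[\mathfrak n,\mathfrak n]$ has spanning image. Let $\ell$ be given by Lemma~\ref{lem:coord}.

Suppose $H$ is not abelian. Choose a linear form $\zeta$ on $\mathfrak n$ which vanishes on $[\mathfrak n,[\mathfrak n,\mathfrak n]]$ but not on $[\mathfrak n,\mathfrak n]$. Then $\omega(v,v'):=\frac12\zeta([v,v'])$ is a non-zero alternating form on $V$. By the Baker-Campbell-Hausdorff formula, $\Theta(h):=(\pi(h),\zeta(\log h))$ is a homomorphism from $H$ to $V\times\R$ with the product
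\[
(v,w)(v',w')=\big(v+v',\,w+w'+\omega(v,v')\big).
\]
We fix coset representatives $r$, including $e$, and extend $\Theta$ to $G$ by $\Theta(hr):=\Theta(h)(\ell(r),0)$. The first coordinate of $\Theta$ is $\ell$. The increment $I(x,s):=\Theta(x)^{-1}\Theta(xs)$ depends only on $Hx$ and $s$. It is a product of $|s|$ elements from a fixed finite set, so its coordinates are bounded by $C|s|$ and $C|s|^2$.

Let $x$ be a uniformly random representative, independent of $a,b$. We put
\[
(v_1,w_1):=I(x,a),\qquad(v_2,w_2):=I(xa,b),\qquad\Omega:=\omega(v_1,v_2).
\]
Then $\E\Omega^2<\infty$. Both $v_1+v_2$ and $w_1+w_2+\Omega$ are functions of $(x,ab)$, and $2\Omega=\omega(v_1+v_2,v_2-v_1)$. By \eqref{eq:mid}, we have $\E[\Omega\mid x,ab]=0$. Hence for all $\lambda>0$,
\[
\E\big[\Omega\sin\big(\lambda(w_1+w_2+\Omega)\big)\big]=0.
\]
By dominated convergence, this implies
\begin{equation}\label{eq:area}
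\E\Omega^2=-\lim_{\lambda\to0}\frac1\lambda\,\E\big[\Omega\sin\big(\lambda(w_1+w_2)\big)\big].
\end{equation}
The coset $Hxa$ is independent of $(a,b)$, and $(-v_1,-w_1)=I(xa,a^{-1})$. So given $Hxa$, the pairs $(-v_1,-w_1)$ and $(v_2,w_2)$ are independent with the same law. As $\ell$ is harmonic, $v_1$ and $v_2$ have conditional mean zero. The conditional means of $v_i\sin(\lambda w_i)$ and of $v_i\cos(\lambda w_i)$ are therefore bounded by
\[
C\sum_s\mu(s)\,|s|\min\big(1,\lambda|s|^2\big)=o\big(\sqrt\lambda\big),
\]
where we used dominated convergence and $|s|\min(1,\lambda|s|^2)\leq\sqrt\lambda\,|s|^2$. Since
\[
\Omega\sin\big(\lambda(w_1+w_2)\big)=\omega\big(v_1\sin(\lambda w_1),v_2\cos(\lambda w_2)\big)+\omega\big(v_1\cos(\lambda w_1),v_2\sin(\lambda w_2)\big),
\]
the limit in \eqref{eq:area} is zero. Thus $\Omega=0$ almost surely, i.e., $\omega$ vanishes on all pairs of increments of $\ell$ at a common vertex. These span $V$ by Lemma~\ref{lem:coord}(iii), so $\omega=0$. This is a contradiction.
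\end{proof}

To complete the classification, we need a walk on an arbitrary virtually abelian group for which \eqref{eq:mid} holds exactly. We will see in Section~\ref{sec:finite} that such a walk cannot always be finitely supported.

\begin{theorem}[Finite dimension]\label{thm:dimension}
A countable group carries a random walk satisfying $CD(0,n)$ for some $n<\infty$ if and only if it is finitely generated and virtually abelian.
\end{theorem}

\begin{proof}
The condition is necessary by Theorems~\ref{thm:moment} and~\ref{thm:abelian}. On a finite group, the uniform measure satisfies $CD(0,4)$ by \eqref{eq:G2}. So let $H\cong\Z^k$ with $k\geq1$ be normal of finite index in $G$. Lemma~\ref{lem:coord}(ii), applied to any finitely supported walk, gives an isometric action of $G$ on $\R^k$. We write $\ell(x):=x\cdot0$ and identify $H$ with the lattice $\ell(H)$. In this proof, $|\cdot|$ is the Euclidean norm, and the constants do not depend on the test function.

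\emph{Step 1: A band-limited walk.} Choose $\rho>0$ such that the closed ball of radius $2\rho$ contains no non-zero vector of the dual lattice of $H$. Let $w>0$ be a radial Schwartz function whose Fourier transform is supported in the ball of radius $\rho$. One can take $w=|u|^2*|u|^2$ where $\hat u\neq0$ is smooth, radial and supported in the ball of radius $\rho/2$. We normalize $w$ such that $\sigma(x):=w(\ell(x))$ is a probability measure on $G$. As the action is isometric, $\sigma(x^{-1}y)=w(\ell(y)-\ell(x))$, so $\sigma$ is a random walk. For $z\in\R^k$, consider the functions
\[
v\mapsto w(v),\qquad v\mapsto v\,w(v),\qquad v\mapsto(z-2v)\,w(v)\,w(z-v).
\]
By Poisson summation, their sums over any translate of $H$ are a fixed multiple of their integrals. The last two integrals vanish. Hence $\sigma$ gives equal mass to all cosets of $H$, the map $\ell$ is harmonic for $\sigma$, and \eqref{eq:mid} holds for $\sigma$ at $x=e$. We mark the operators belonging to $\sigma$ with a superscript, and $a,b$ now have law $\sigma$. By \eqref{eq:harm}, for every linear form $\xi$ and every $g$ of polynomial growth,
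\begin{equation}\label{eq:radical}
\Gamma_2^\sigma(\xi\circ\ell,g)(e)=0.
\end{equation}

\emph{Step 2: Adding long translations.} Let $m:=3k+1$, and let $\nu$ be the probability measure on $H$ proportional to $(1+|h|)^{-m}$. It is symmetric and invariant under conjugation by $G$. For $t>0$, the operator $\Delta:=\Delta^\sigma+t\Delta^\nu$ is a multiple of the Laplacian of a random walk. Let $f$ be bounded with $f(e)=0$, and set
\[
\partial f(h,x):=f(hx)-f(h)-f(x),\qquad M:=\sum_{h,x}\nu(h)\sigma(x)\,\partial f(h,x)^2.
\]
Let $h$ have law $\nu$ and be independent of $a$. Then $(a,ah)$ and $(a,ha)$ have the same law. With $D:=\partial f(h,a)$, the coefficient of $t$ in $2\Gamma_2f(e)$ is therefore
\[
\frac12\E\big[(D+f(h))^2-f(h)^2\big]+\frac12\E\big[(D+f(a))^2-f(a)^2\big]-\E\big[(f(a)+f(h))D\big]=M.
\]
The coefficient of $t^2$ is non-negative by \eqref{eq:swap}. Thus,
\begin{equation}\label{eq:mixed}
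\Gamma_2f(e)\geq\Gamma_2^\sigma f(e)+\frac t2M.
\end{equation}

\emph{Step 3: Decomposition of $f$.} Fix a basis $e_1,\ldots,e_k$ of $H$ and coset representatives $r$, including $e$. Let $\xi$ be the linear form with $\xi(e_i)=f(e_i)$, and put $f_0:=f-\xi\circ\ell$. Then $\partial f_0=\partial f$ on $H\times G$, and $f_0(x+e_i)-f_0(x)=\partial f(x,e_i)$ for $x\in H$. Following a lattice path from the origin gives
\[
|f_0(h)|\leq\sum_{x\in H,\;|x|\leq C|h|}\;\sum_i|\partial f(x,e_i)|.
\]
As $\nu$ is symmetric and $m>3k$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{eq:Dnu}
|\Delta^\nu f(e)|=\Big|\sum_h\nu(h)f_0(h)\Big|\leq C\sum_{x,i}(1+|x|)^{k-m}|\partial f(x,e_i)|\leq C\sqrt M.
\end{equation}
We split $f_0=\chi+f_1$, where
\[
\chi(hr):=f_0(r),\qquad f_1(hr):=f_0(h)+\partial f(h,r).
\]
If $s$ is one of the $e_i$ or a representative, then $|\partial f(x,s)|\leq C(1+|x|)^{m/2}\sqrt M$. Hence $|f_1|\leq C(1+|\ell|)^{k+m/2}\sqrt M$. We write $\|g\|^2:=\E g(a)^2+\E g(ab)^2$. Since $w$ is a Schwartz function, $\|f_1\|^2\leq CM$.

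\emph{Step 4: Conclusion.} The cosets of $a$ and $ab$ are independent and uniform, so \eqref{eq:G2} gives
\[
4\Gamma_2^\sigma\chi(e)=3\Var\chi(a)+\big(\E\chi(a)\big)^2\geq\frac12\|\chi\|^2.
\]
On functions vanishing at $e$, the bilinear form $\Gamma_2^\sigma(\cdot,\cdot)(e)$ is bounded with respect to $\|\cdot\|$. By \eqref{eq:radical},
\[
\Gamma_2^\sigma f(e)=\Gamma_2^\sigma(\chi+f_1)(e)\geq\frac18\|\chi\|^2-C\|\chi\|\sqrt M-CM\geq\frac1{16}\|\chi\|^2-C_0M,
\]
where $C_0$ does not depend on $t$. We choose $t:=2C_0+2$. Then $\Gamma_2f(e)\geq\frac1{16}\|\chi\|^2+M$ by \eqref{eq:mixed}. On the other hand, \eqref{eq:Dnu} shows
\[
|\Delta f(e)|\leq|\Delta^\sigma(\chi+f_1)(e)|+t|\Delta^\nu f(e)|\leq C\big(\|\chi\|+\sqrt M\big).
\]
These two estimates give $CD(0,n)$ with finite $n$.
\end{proof}

\section{Finite support}\label{sec:finite}

For finitely supported walks, the midpoint property \eqref{eq:mid} imposes an arithmetic condition on the group.

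\begin{theorem}[Finite support]\label{thm:finite}
A group $G$ carries a finitely supported random walk satisfying $CD(0,\infty)$ if and only if $G$ acts isometrically on some $\R^k$ such that the stabilizer of $0$ is finite and the orbit $G\cdot0$ is a lattice.
\end{theorem}

\begin{proof}
Let $\mu$ be such a walk. By Theorem~\ref{thm:abelian}, there is a normal subgroup $H\cong\Z^k$ of finite index. We take the action and the map $\ell$ from Lemma~\ref{lem:coord}(ii). The stabilizer of $0$ meets $H$ trivially, so it is finite.

Fix a linear form $\xi$. For $t\in\R$, we define an operator on the complex valued functions on $G/H$ by
\[
Q_tf(x):=\sum_s\mu(s)\,e^{it\xi(\ell(xs)-\ell(x))}f(xs).
\]
Denoting $t$-derivatives by a prime, \eqref{eq:mid} gives
\[
(Q_tQ_t'-Q_t'Q_t)f(x)=i\,\E\Big[\xi\big(\ell(xab)-2\ell(xa)+\ell(x)\big)\,e^{it\xi(\ell(xab)-\ell(x))}f(xab)\Big]=0.
\]
The eigenvalue $1$ of the symmetric matrix $Q_0$ is simple. For small $t$, it continues to an algebraically simple eigenvalue $\lambda_t$ of $Q_t$ with a smooth eigenvector $u_t$, where $u_0=1$. As $Q_t'$ commutes with $Q_t$, the vector $Q_t'u_t$ is a multiple of $u_t$. Differentiating $Q_tu_t=\lambda_tu_t$ shows that $(Q_t-\lambda_t)u_t'$ is a multiple of $u_t$. By simplicity, $u_t'$ is itself a multiple of $u_t$. So the eigenspace does not move, and $Q_t1=\lambda_t1$ for small $t$.

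Thus, the characteristic function of $\xi(\ell(xa)-\ell(x))$ does not depend on $x$ near $t=0$. It is analytic because $\mu$ is finitely supported, and $\xi$ was arbitrary. Hence the law of $\ell(xa)-\ell(x)$ does not depend on $x$. Its support $D$ is symmetric since $\mu$ is. We have $\ell(G)+D\subset\ell(G)$, and every $\ell(x)$ is a sum of elements of $D$. So $\ell(G)$ is the additive group generated by $D$. Being a finite union of translates of $\ell(H)$, it is a lattice.

Conversely, suppose $L=G\cdot0$ is a lattice and the stabilizer is finite. The linear part of every $x\in G$ maps $L$ onto $L-x\cdot0=L$. Let $D$ be the intersection of $L$ with a ball around $0$, so large that $D$ generates $L$. Then $D$ is invariant under all linear parts. Let $\mu$ be uniform on the finite symmetric set $\{s:s\cdot0\in D\}$. For every $x$, the point $xa$ is uniform on $\{y:y\cdot0\in x\cdot0+D\}$. In particular, $\mu$ generates $G$.

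The pair $(a\cdot0,ab\cdot0)$ has the law of $(\alpha,\alpha+\beta)$, where $\alpha,\beta$ are independent and uniform on $D$. Given this pair, $a$ and $ab$ are independent and uniform in their fibers. Let $\bar f(v)$ be the mean of $f$ over $\{y:y\cdot0=v\}$, and let $\tau:=\E\Var(f(a)\mid a\cdot0)$. Then
\[
\E\big(f(ab)-2f(a)\big)^2\geq\E\big(\bar f(\alpha+\beta)-2\bar f(\alpha)\big)^2+4\tau
\qquad\text{and}\qquad\Var f(a)=\Var\bar f(\alpha)+\tau.
\]
Now \eqref{eq:G2}, together with \eqref{eq:swap} on the abelian group $L$, gives $CD(0,\infty)$.
\end{proof}

\section{Applications}

We apply the classification to families of finite graphs and to fundamental groups of flat manifolds.

\subsection{Finite quotients and expanders}

The standard algebraic expanders are finite quotients of a fixed group. For all families of this type, we can say exactly when non-negative curvature is possible.

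\begin{corollary}\label{cor:box}
Let $G$ be a countable group, and let $N_1\supset N_2\supset\ldots$ be normal subgroups of finite index with trivial intersection. There is a random walk on $G$ whose images on all $G/N_i$ satisfy $CD(0,\infty)$ if and only if $G$ is amenable. There is one whose images satisfy $CD(0,n)$ with a common $n<\infty$ if and only if $G$ is finitely generated and virtually abelian.
\end{corollary}

\begin{proof}
By Theorems~\ref{thm:amenable} and~\ref{thm:dimension}, it suffices to show that $\mu$ satisfies $CD(0,n)$ if and only if all its images do, where $n\in(0,\infty]$. One implication follows by lifting functions from $G/N_i$ to $G$. For the other, let $f$ be finitely supported. The functions $f_i(x):=\sum_{y\in xN_i}f(y)$ live on $G/N_i$, are bounded by $\|f\|_1$, and converge pointwise to $f$. By \eqref{eq:G2} and dominated convergence, the curvature inequality passes to $f$. In the same way, it passes from finitely supported to bounded functions.
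\end{proof}

So one set of weights makes all the finite lamplighter groups $(\Z/2\Z)\wr(\Z/2^i\Z)$ non-negatively curved. No set of weights does this for the quotients of a free group constructed in \cite{AGS}, although these embed coarsely into Hilbert space and are therefore not expanders.

\subsection{Flat manifolds without a non-negatively curved Cayley graph}

Every finite group is the holonomy group of a closed flat manifold \cite{AK}. Taking a non-solvable holonomy group, we obtain a fundamental group which is finitely generated, torsion-free, virtually abelian and not solvable. It satisfies $CD(0,n)$ for a suitable walk by Theorem~\ref{thm:dimension}. By the next corollary, none of its locally finite Cayley graphs satisfies $CD(0,\infty)$, whatever symmetric weights are put on the generators.

\begin{corollary}\label{cor:flat}
A torsion-free group with a finitely supported random walk satisfying $CD(0,\infty)$ is solvable.
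\end{corollary}

\begin{proof}
By Theorem~\ref{thm:finite}, $G$ acts simply transitively by isometries on a lattice $L$. The linear parts preserve $L$ and hence form a finite group. So the translations in $G$ form an abelian normal subgroup $T$ of finite index, and $G/T$ acts simply transitively by affine maps on the finite abelian group $L/T$. We conclude with an argument from \cite{ESS}. For a prime $p$, let $B\subset L/T$ be the subgroup of elements of order prime to $p$. It is invariant under the linear parts, so $\{g\in G/T:g\cdot0\in B\}$ is a subgroup of order $|B|$. Thus $G/T$ has a $p$-complement for every prime $p$. By Hall's theorem \cite{Ha}, such a finite group is solvable.
\end{proof}

By Theorem~\ref{thm:abelian}, the walks of Theorem~\ref{thm:amenable} on a finitely generated group must have infinite second moment unless the group is virtually abelian. We do not know which groups carry a walk satisfying $CD(0,\infty)$ with a finite moment of a given order $p<2$.

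\end{document}
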